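\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dv}{\mathrm{div}}
\numberwithin{equation}{section}

\begin{document}
\title[Grothendieck rings without weak factorization]{Birational morphisms,
Grothendieck rings and Serre invariants without weak factorization}
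\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, Larsen and Lunts use weak factorization to identify
the Grothendieck ring of varieties modulo the affine line with the free
abelian group on stable birational classes. We prove that their theorem
follows from log resolution of singularities alone, over any field. It follows
that, over a field of positive characteristic with log resolution, the
Grothendieck ring differs from its modified version. Assuming a stronger form
of resolution, we also extend the motivic Serre invariant and the fixed point
theorem of Esnault and Nicaise to positive characteristic. Our main tool is
the non-log-canonical locus of a pluricanonical form.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a field, and let $\LL$ be the class of $\A^1_F$ in the Grothendieck
ring $K_0(\Var_F)$. If $F$ has characteristic zero, the theorem of Larsen and
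Lunts \cite{LL}, \cite{bittner} gives an isomorphism
\begin{equation}\label{eq-LL}
\Z[\SB_F]\xrightarrow{\ \sim\ }K_0(\Var_F)/(\LL),
\end{equation}
where $\SB_F$ is the set of stable birational classes. Its proof rests on the
weak factorization theorem \cite{AKMW}. So does Nicaise's construction of an
additive motivic Serre invariant \cite{nicaise}, from which Esnault and
Nicaise \cite{EN} deduce that a finite $\ell$-group acting on an affine space
has a rational fixed point over certain henselian fields of characteristic
zero.

Much less is known in characteristic $p$. The following question, recalled in
\cite[\S\,2.3]{EN} (see also \cite{NS}, \cite{NO}), is typical: can a
non-trivial purely inseparable extension of $F$ have class $1$ in
$K_0(\Var_F)$? Two tools are missing here, resolution of singularities and
weak factorization. The first does not automatically supply the second,
because the proof in \cite{AKMW} needs resolutions that are canonical.

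The purpose of this paper is to remove the second obstacle. The main theorem
(\ref{thm-LL}) says that \eqref{eq-LL} holds over every field, perfect or not,
over which log resolutions exist. We ask for no functoriality, and for no
control of the locus that is modified. As a corollary (\ref{cor-insep}), the
classes of the finite extensions of such a field are linearly independent, and
in characteristic $p$ there are always universally homeomorphic varieties
whose classes differ modulo $\LL$. Assuming the usual stronger form of
resolution, we also construct the additive Serre invariant in characteristic
$p$ (\ref{thm-serre}) and extend the fixed point theorem of \cite{EN}
(\ref{thm-fixed}, \ref{cor-fixed}).

We stress that resolution remains a hypothesis in this paper. It is known in
dimension at most three, where our results are unconditional (Remarks
\ref{rem-three} and \ref{rem-three2}). The report \cite{JS} sketches a proof
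of resolution in characteristic large with respect to the dimension, and
mentions a formalized proof in every characteristic. We have not examined the
latter, and do not know whether it gives the logarithmic form that we need.

The closest earlier work is that of Annala, Satriano and Sundbo \cite{ASS}.
Assuming a weak form of resolution, they extend the Hodge polynomial to
$K_0(\Var_F)$, and they deduce that there are universally homeomorphic
surfaces with distinct classes. Their invariants are cohomological, whereas
\eqref{eq-LL} determines the whole quotient by $\LL$. A conditional proof of
the fixed point theorem in arbitrary characteristic, based on logarithmic
geometry, was given by Bultot \cite{bultot}.

The geometric heart of the paper is Theorem \ref{thm-fibres}: a proper
birational morphism of regular varieties does not change the class of a closed
subset modulo $\LL$. We increase the poles of a pluricanonical form
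continuously, so that its non-log-canonical locus absorbs the exceptional
divisors a few at a time. By induction on the dimension, the class of each
absorbed piece can be computed on any birational model, and on a suitable
model the piece is a product with $\A^1$. The product structure is a
logarithmic refinement of Abhyankar's ruledness theorem \cite{abhyankar}. The
variation of the poles is inspired by the use of the minimal model program in
the study of dual complexes \cite{dFKX}. Residues of logarithmic forms play a
related role in \cite{CKT}.

\section{Preliminaries and notations}

\subsection{Notations}
We fix a field $F$. Varieties are reduced, separated and of finite type over
$F$. A divisor on a regular variety is \emph{snc} if it has strict normal
crossings; its strata are then regular, but need not be smooth over $F$. We
write $\kappa(\cdot)$ for the residue field of a point or of a valuation.

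A regular variety $X$ is a local complete intersection over $F$, so it has an
invertible canonical sheaf $\omega_X$ \cite[\S\,6.4]{liu}. The usual formulas
for adjunction and for blow-ups with regular center hold. If $X$ is integral
with function field $\mathcal{K}$, the generic stalk of $\omega_X$ depends
only on $\mathcal{K}/F$, and we denote it by $\omega_{\mathcal{K}}$.

\subsection{Resolution of singularities}
\begin{definition}
Let $U$ be a dense open subset of an integral variety $X$. An \emph{snc-model
of $U$ over $X$} is a proper birational morphism $X'\to X$ that is an
isomorphism over $U$, such that $X'$ is regular and $X'\setminus U$ is an snc
divisor.
\end{definition}

We consider two conditions on $F$.
\begin{itemize}
\item[(R)] For every integral variety $X$, every dense open subset of $X$
contains a dense open subset that has an snc-model over $X$.
\item[(R$^+$)] For every integral variety $X$, every regular dense open subset
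of $X$ has an snc-model over $X$.
\end{itemize}
Both hold in characteristic zero, by Hironaka's theorem. Over every field,
both hold for $X$ of dimension at most three \cite{CP}, \cite{CJS}. By blowing
up first, we can require that finitely many given ideals, trivial on the given
open set, become invertible on the model.

\subsection{Grothendieck groups}
As in \cite{NO}, we denote by $K_n$ the abelian group generated by the classes
of the varieties of dimension at most $n$, subject to the scissor relations
among these varieties. The group $K_0(\Var_F)$ is the direct limit of the
$K_n$. Let $\overline{K}_n$ be the quotient of $K_n$ by the subgroup generated
by the classes $[Y\times\A^1]$ with $\dim Y\leq n-1$.

We write $C\equiv_n C'$ if two constructible sets of dimension at most $n$
have the same class in $\overline{K}_n$. This implies $C\equiv_{n+1}C'$. If
$P$ is the projective bundle of a non-zero vector bundle on $Y$ and
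$\dim P\leq n$, then the cell decomposition of projective space gives
\begin{equation}\label{eq-bundle}
P\equiv_n Y.
\end{equation}

\section{Pluricanonical forms}\label{sec-forms}

A \emph{form} on a function field $\mathcal{K}$ is a non-zero element $\theta$
of $\omega_{\mathcal{K}}^{\otimes m}$, with $m>0$ even. If $v$ is the
valuation of a prime divisor $E$ on a regular model of $\mathcal{K}$, its
\emph{log discrepancy} is
$$a_\theta(v)=a_\theta(E)=1+\ord_E(\theta)/m.$$
It is unchanged when we replace $\theta$ by a power. If $a_\theta(v)=0$, then
adjunction at the generic point of $E$ defines a form $\Res_v\theta$ on
$\kappa(v)$. Both constructions depend only on $v$ and $\theta$.

\begin{definition}
An \emph{snc-pair} $(X,\theta)$ is a regular integral variety $X$ with a form
$\theta$ on its function field such that the support of $\dv(\theta)$ is snc.
We denote by $X^+(\theta)$, or by $X^+$, the complement in $X$ of the prime
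divisors $E$ with $a_\theta(E)<0$.
\end{definition}

If $E\subset X$ is a prime divisor with $a_\theta(E)=0$, then
$\dv(\Res_E\theta)=(\dv(\theta)+mE)|_E$. Hence $(E,\Res_E\theta)$ is an
snc-pair, and
\begin{equation}\label{eq-adj}
E^+=E\cap X^+.
\end{equation}

Let $z$ be a point of an snc-pair $(X,\theta)$. A regular system of parameters
$x_1,\ldots,x_c$ of $\OO_{X,z}$ is \emph{adapted} if $\dv(\theta)$ is
supported on $x_1\cdots x_c=0$. We write $a_\theta(x_i)$ for the log
discrepancy of $x_i=0$. On the blow-up of $\Spec\OO_{X,z}$ at $z$, the divisor
of $\theta$ is supported on the total transform of $x_1\cdots x_c=0$, which is
snc. The exceptional divisor $E$ satisfies
\begin{equation}\label{eq-sum}
a_\theta(E)=a_\theta(x_1)+\cdots+a_\theta(x_c).
\end{equation}

Now let $v$ be a divisorial valuation with center $z$. We blow up $z$,
localize at the center of $v$, and repeat. By a theorem of Zariski
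\cite[2.45]{KM}, we reach the valuation ring of $v$ after finitely many steps:
\begin{equation}\label{eq-zariski}
\OO_{X,z}=\OO_0\subset\OO_1\subset\cdots\subset\OO_r=\OO_v.
\end{equation}
We denote by $z_j$ the closed point of $\Spec\OO_j$. Each $\OO_j$ is regular
and has an adapted system of parameters. For $j>0$, we can choose this system
to contain an equation of the last exceptional divisor.

\begin{lemma}\label{lemm-lc}
Let $(X,\theta)$ be an snc-pair, and let $v$ be a divisorial valuation with
center $z\in X$.
\begin{enumerate}
\item If $z\in X^+$, then $a_\theta(v)\geq 0$.
\item If $\dv(\theta)=-mS$ for a regular prime divisor $S$, and
$v\neq\ord_S$, then $a_\theta(v)\geq 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases, \eqref{eq-sum} shows that all log discrepancies that occur
along \eqref{eq-zariski} are non-negative. This gives (1). In case (2), we
have $a_\theta(v)=1$ if $r=0$. Otherwise, the first exceptional divisor has
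log discrepancy at least $1$, and by \eqref{eq-sum} the log discrepancies of
the successive exceptional divisors do not decrease.
\end{proof}

The next result does not use resolution of singularities.

\begin{prop}\label{prop-split}
Let $(X,\theta)$ be an snc-pair. Let $v$ be a divisorial valuation with center
$z\in X\setminus X^+$, and assume that $a_\theta(v)=0$. Then
$\kappa(v)=\kappa_0(u)$, where $\kappa_0$ is a subfield containing $\kappa(z)$
and $u$ is transcendental over $\kappa_0$, in such a way that
\begin{equation}\label{eq-split}
\Res_v\theta=\theta_0\otimes u^d\,(du/u)^{\otimes m}
\end{equation}
for a form $\theta_0$ on $\kappa_0$ and an integer $d\neq 0$.
\end{prop}
\begin{proof}
We say that $v$ is \emph{monomial at stage $j$} if $\OO_j$ has an adapted
system of parameters whose initial forms in the graded ring of $v$ are
algebraically independent over $\kappa(z_j)$. This holds for $j=r$. Let $j$ be
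the first stage at which it holds, and let $x_1,\ldots,x_c$ be such a system.
Put $a_i=a_\theta(x_i)$.

We claim that the $a_i$ are not all zero. If $j=0$, one of them is negative,
because $z\notin X^+$. Suppose that $j>0$ and that all $a_i$ vanish. Choose
adapted parameters $y_1,\ldots,y_e$ in $\OO_{j-1}$, and let $T$ be the total
transform of $y_1\cdots y_e=0$. Each divisor $x_i=0$ is a pole of $\theta$,
hence a component of $T$. Since $T$ is snc and $z_j$ has codimension $c$, these
are all the components of $T$ through $z_j$, and $z_j$ is the generic point of
their intersection. One of them is the exceptional divisor. After renumbering,
we have, up to units,
$$x_1=y_1,\qquad x_i=y_i/y_1\quad(2\leq i\leq c),$$
and the residues of $y_{c+1}/y_1,\ldots,y_e/y_1$ in $\kappa(z_j)$ are
algebraically independent over $\kappa(z_{j-1})$. Thus the initial forms of
$y_1,\ldots,y_e$ are algebraically independent over $\kappa(z_{j-1})$. This
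contradicts the choice of $j$, and proves the claim.

Put $w_i=v(x_i)>0$. Then $v$ is the monomial valuation with weight vector $w$,
and $w$ is primitive. Let $D$ be the divisor $x_1\cdots x_c=0$. We can extract
$v$ by successive blow-ups of strata of $D$ and of its reduced total
transforms. The resulting divisor $E$ is a smooth proper toric variety over
$\kappa(z_j)$, with character lattice
$$M=\{\mu\in\Z^c\mid\langle\mu,w\rangle=0\}.$$
Write $\theta=x^{ma}\vartheta$, where $x^{ma}=\prod x_i^{ma_i}$ and
$\vartheta$ generates $\omega(D)^{\otimes m}$. Blow-ups of strata preserve the
log canonical sheaf. Hence $\langle a,w\rangle=a_\theta(v)=0$, and
$\Res_v\vartheta$ generates $\omega_E(\partial E)^{\otimes m}$, where
$\partial E$ is the toric boundary.

By the claim, $ma$ is a non-zero element of $M$. We can therefore choose a
basis $u_1,\ldots,u_{c-1}$ of the characters such that $x^{ma}$ restricts to
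$u_1^d$ with $d\neq 0$. The units on $E$ are the elements of
$\kappa(z_j)^\times$, so
$$\Res_v\vartheta=\theta_1\otimes\Big(\frac{du_1}{u_1}\wedge\cdots\wedge
\frac{du_{c-1}}{u_{c-1}}\Big)^{\otimes m}$$
for a form $\theta_1$ on $\kappa(z_j)$. We take $u=u_1$ and
$\kappa_0=\kappa(z_j)(u_2,\ldots,u_{c-1})$.
\end{proof}

\section{Birational morphisms}\label{sec-bir}

\begin{theorem}\label{thm-fibres}
Assume that \textup{(R)} holds in dimension at most $n$.
\begin{enumerate}
\item Let $\pi:X'\to X$ be a proper birational morphism of regular integral
varieties of dimension $n$. Then $\pi^{-1}(Z)\equiv_{n-1}Z$ for every closed
subset $Z\subsetneq X$. In particular, $X'\equiv_n X$.
\item Let $(X_1,\theta)$ and $(X_2,\theta)$ be snc-pairs of dimension $n$ with
the same function field and the same form. Assume that $X_1$ and $X_2$ are
proper over a variety $B$, by morphisms that agree at the generic point. Then
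$X_1^+\equiv_n X_2^+$.
\end{enumerate}
\end{theorem}

We prove the two statements together, by induction on $n$. They are trivial
for $n=0$. \emph{Until the end of the proof, we assume that $n>0$, that
\textup{(R)} holds in dimension at most $n$, and that the theorem holds in
dimension $n-1$.}

\begin{lemma}\label{lemm-divisor}
Let $(X,\theta)$ and $(X',\theta)$ be snc-pairs of dimension $n$, and let
$X'\to X$ be a proper birational morphism. Let $P\subset X'$ be a prime
divisor that maps into $X\setminus X^+$ and satisfies $a_\theta(P)=0$. Then
$P\cap X'^+\equiv_{n-1}0$.
\end{lemma}
\begin{proof}
Let $B$ be the image of $P$ in $X$. We apply Proposition \ref{prop-split} to
$(X,\theta)$ and $v=\ord_P$. The field $\kappa_0$ contains the function field
of $B$. By (R), it has a model $Y_0$, proper over $B$, such that
$(Y_0,\theta_0)$ is an snc-pair. By \eqref{eq-split}, the variety
$Y=Y_0\times\Pro^1$ with the form $\Res_P\theta$ is an snc-pair, and the
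divisors $u=0$ and $u=\infty$ have log discrepancies $d/m$ and $-d/m$. Exactly
one of these numbers is negative, so $Y^+\cong Y_0^+\times\A^1$. By
\eqref{eq-adj} and Theorem \ref{thm-fibres}(2) in dimension $n-1$, we find
$$P\cap X'^+=P^+\equiv_{n-1}Y^+\equiv_{n-1}0.$$
\end{proof}

\begin{prop}\label{prop-walls}
Let $(X,\theta)$ be an snc-pair of dimension $n$. Let $U\subset X$ be a dense
open subset disjoint from the support of $\dv(\theta)$, and let $\pi:X'\to X$
be an snc-model of $U$. Then $X'^+$ contains $\pi^{-1}(X^+)$, and the
complement $W=X'^+\setminus\pi^{-1}(X^+)$ satisfies $W\equiv_{n-1}0$.
\end{prop}
\begin{proof}
Note that $(X',\theta)$ is an snc-pair. The inclusion follows from Lemma
\ref{lemm-lc}(1). By inclusion and exclusion over a finite open cover of $X$,
we may assume that the divisor $H=X\setminus X^+$ has an equation $h$.

Let $E_i$, $i\in I$, be the irreducible components of $\pi^{-1}(H)$, and put
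$$s_i=a_\theta(E_i)/\ord_{E_i}(h).$$
Then $W$ is the union of all the $E_i$, minus those with $s_i<0$. It is the
disjoint union, over $s\geq 0$, of the sets
$$W_s=\Big(\bigcup_{s_i=s}E_i\Big)\setminus\Big(\bigcup_{s_j<s}E_j\Big).$$
We fix a value $s\geq 0$ among the $s_i$, and show that $W_s\equiv_{n-1}0$.

After replacing $\theta$ by a power, we may assume that $ms$ is an integer.
Put $\theta_s=h^{-ms}\theta$. Then $(X,\theta_s)$ and $(X',\theta_s)$ are
snc-pairs, and
$$a_{\theta_s}(E_i)=(s_i-s)\,\ord_{E_i}(h).$$
Hence
$$X^+(\theta_s)=X\setminus H,\qquad
X'^+(\theta_s)=X'\setminus\bigcup_{s_j<s}E_j.$$
By inclusion and exclusion, it is enough to show that
$Y\cap X'^+(\theta_s)\equiv_{n-1}0$ whenever $Y$ is a connected component of
the intersection of a non-empty family of divisors $E_i$ with $s_i=s$.

Let $X''$ be the blow-up of $X'$ along $Y$, and let $P\subset X''$ be the
inverse image of $Y$. (If $Y$ is a divisor, then $X''=X'$ and $P=Y$.) Then
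$(X'',\theta_s)$ is an snc-pair, and $a_{\theta_s}(P)=0$ by \eqref{eq-sum}.
The divisors $E_j$ with $s_j<s$ are transversal to $Y$. Therefore
$P\cap X''^+(\theta_s)$ is a projective bundle over $Y\cap X'^+(\theta_s)$.
Since $P$ maps into $H$, the result follows from Lemma \ref{lemm-divisor} and
\eqref{eq-bundle}.
\end{proof}

\begin{lemma}\label{lemm-regular}
Let $X$ be a regular integral variety of dimension $n$, and let $S\subsetneq X$
be a regular integral closed subvariety. Let $\sigma:X''\to X$ be an snc-model
of a dense open subset of $X\setminus S$, on which the ideal of $S$ becomes
invertible. Then $\sigma^{-1}(S)\equiv_{n-1}S$.
\end{lemma}
\begin{proof}
The morphism $\sigma$ factors through the blow-up of $X$ along $S$. By
\eqref{eq-bundle}, we may thus assume that $S$ is a divisor. Working locally
on $X$, we may also assume that $S$ has an equation $h$ and that $\omega_X$
has a generator $\eta$. The strict transform $S''$ of $S$ is a component of an
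snc divisor, so it is regular. Theorem \ref{thm-fibres}(1) in dimension $n-1$
gives $S''\equiv_{n-1}S$.

Put $\theta=h^{-1}(\eta/h)^{\otimes m}$, so that $a_\theta(S)=-1/m$. By Lemma
\ref{lemm-lc}(2), every prime divisor $E\neq S''$ of $X''$ satisfies
$a_\theta(E)\geq 1-\ord_E(h)/m$. For large $m$ we therefore have
$X^+=X\setminus S$ and $X''^+=X''\setminus S''$. Now Proposition
\ref{prop-walls} says that $\sigma^{-1}(S)\setminus S''\equiv_{n-1}0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fibres}]
(1) Choose closed subvarieties $Z=Z_0\supset\cdots\supset Z_r=\emptyset$ such
that each $Z_i\setminus Z_{i+1}$ is regular and integral, and choose such a
filtration of $\pi^{-1}(Z)$ as well. By (R), there is an snc-model
$\rho:X''\to X'$ of a dense open subset of $X'\setminus\pi^{-1}(Z)$ on which
$\pi$ is an open immersion, such that the ideals of all members of both
filtrations become invertible on $X''$. Then $\pi\circ\rho$ is an snc-model
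over $X$.

We apply Lemma \ref{lemm-regular} to $Z_i\setminus Z_{i+1}$ inside
$X\setminus Z_{i+1}$ and sum over $i$. We do the same on $X'$. This yields
$$Z\equiv_{n-1}\rho^{-1}\pi^{-1}(Z)\equiv_{n-1}\pi^{-1}(Z).$$
If we choose $Z$ such that $\pi$ is an isomorphism over $X\setminus Z$, we
obtain $X'\equiv_n X$.

(2) Let $U$ be a common dense open subset of $X_1$ and $X_2$ on which $\theta$
has neither zeros nor poles. Its closure in $X_1\times_B X_2$ is proper over
both factors. Applying (R) to this closure, and shrinking $U$, we find a
variety $X_3$ that is an snc-model of $U$ over both $X_1$ and $X_2$. Let
$\pi_i:X_3\to X_i$ be the two morphisms. By Proposition \ref{prop-walls} and
part (1),
$$X_3^+\equiv_n\pi_i^{-1}(X_i^+)\equiv_n X_i^+\qquad(i=1,2).$$
\end{proof}

\begin{remark}
In Batyrev's stringy invariants \cite{batyrev}, a divisor of log discrepancy
$a\neq 0$ has weight $(\LL-1)/(\LL^a-1)$. Formally, this weight tends to $1$
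if $a>0$ and to $0$ if $a<0$ as $\LL\to 0$. So Theorem \ref{thm-fibres}(2) can
be read as a change of variables formula at $\LL=0$. It cannot be obtained by
specializing the usual formula, in which $\LL$ is inverted.
\end{remark}

\section{The Larsen--Lunts theorem}

Let $\Bir_n$ be the set of $F$-isomorphism classes $\{\mathcal{K}\}$ of
finitely generated extensions of $F$ of transcendence degree $n$. The set
$\SB_F$ is the direct limit of the $\Bir_n$ under the maps
$\{\mathcal{K}\}\mapsto\{\mathcal{K}(u)\}$.

\begin{theorem}\label{thm-LL}
If \textup{(R)} holds in dimension at most $n$, there is an isomorphism of
groups
$$\alpha_n:\Z[\Bir_n]\to\overline{K}_n$$
that sends a function field to the class of any of its regular proper models.
If \textup{(R)} holds in every dimension, the $\alpha_n$ induce an isomorphism
of groups
$$\Z[\SB_F]\to K_0(\Var_F)/(\LL).$$
In particular, two regular proper integral varieties then have the same class
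modulo $\LL$ if and only if they are stably birational.
\end{theorem}
\begin{proof}
Regular proper models exist by (R), and any two are dominated by a third. So
$\alpha_n$ is well defined, by Theorem \ref{thm-fibres}(1). By (R) and
induction on the dimension, $K_n$ is generated by the classes of regular
proper integral varieties $Y$. Since $Y\equiv_n Y\times\Pro^{n-\dim Y}$, the
map $\alpha_n$ is surjective.

We construct a left inverse $\beta$ by induction on $n$. The case $n=0$ is
clear. For $C$ of dimension at most $n-1$, let $\gamma(C)$ be the image of
$\alpha_{n-1}^{-1}[C]$ in $\Z[\Bir_n]$. We call an integral variety $U$ of
dimension $n$ \emph{small} if it is a dense open subset of a regular proper
variety $X$. In that case we put
$$\beta(U)=\{F(U)\}-\gamma(X\setminus U).$$
This does not depend on $X$. Indeed, two choices $X_1$ and $X_2$ are dominated
by a regular proper model $X_3$, through morphisms that are isomorphisms over
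a dense open subset $U'$ of $U$. Theorem \ref{thm-fibres}(1) gives
$$X_1\setminus U'\equiv_{n-1}X_3\setminus U'\equiv_{n-1}X_2\setminus U',$$
and we subtract the class of $U\setminus U'$. Moreover, for every dense open
$U'\subset U$, we have
\begin{equation}\label{eq-shrink}
\beta(U)=\beta(U')+\gamma(U\setminus U').
\end{equation}

Any variety $Y$ of dimension at most $n$ contains disjoint small open
subvarieties $U_i$ whose complement $C$ has dimension at most $n-1$. We put
$\beta(Y)=\sum\beta(U_i)+\gamma(C)$. By \eqref{eq-shrink}, this is independent
of the choice of the $U_i$. Given a closed subset of $Y$, we can choose each
$U_i$ inside it or disjoint from it. So $\beta$ respects the scissor
relations.

It remains to see that $\beta(Y\times\A^1)=0$ for $Y$ regular, proper and
integral of dimension at most $n-1$. If $\dim Y<n-1$, this holds because
$\gamma(Y\times\A^1)=0$. If $\dim Y=n-1$, the compactification $Y\times\Pro^1$
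gives
$$\beta(Y\times\A^1)=\{F(Y)(u)\}-\gamma(Y)=0.$$
Thus $\beta$ is defined on $\overline{K}_n$, and $\beta\circ\alpha_n$ is the
identity. The remaining assertions follow by passing to the limit over $n$.
\end{proof}

\begin{remark}\label{rem-three}
For $n\leq 3$, the map $\alpha_n$ is an isomorphism over every field. In
characteristic zero, we obtain a proof of the theorem of Larsen and Lunts from
Hironaka's theorem alone. Over a perfect field, regular varieties are smooth,
so that \eqref{eq-LL} is an isomorphism of rings for the usual product on
$\Z[\SB_F]$.
\end{remark}

The modified Grothendieck ring $K_0^{\mathrm{mod}}(\Var_F)$ is obtained from
$K_0(\Var_F)$ by identifying the source and the target of every finite,
surjective, purely inseparable morphism \cite[\S\,2.3]{EN}.

\begin{cor}\label{cor-insep}
Assume that $F$ satisfies \textup{(R)}.
\begin{enumerate}
\item The classes $[\Spec F']$, where $F'$ runs through the finite extensions
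of $F$ up to isomorphism, are linearly independent in $K_0(\Var_F)/(\LL)$.
\item If $F$ has characteristic $p>0$, then the projection
$$K_0(\Var_F)\to K_0^{\mathrm{mod}}(\Var_F)$$
is not injective. Its kernel is not contained in $(\LL)$.
\end{enumerate}
\end{cor}
\begin{proof}
The field $F'$ is the algebraic closure of $F$ in $F'(u_1,\ldots,u_r)$, so it
is determined by its stable birational class. This proves (1), and also (2) if
$F$ is imperfect.

Let $F$ be perfect, with algebraic closure $F^a$. Over some finite extension
$F'$ of $F$, there is a smooth projective curve $C$ of genus two whose moduli
point is not defined over $\mathbb{F}_p$. Then $C$ and its Frobenius twist
$C^{(p)}$ are not isomorphic over $F^a$. The relative Frobenius on the second
factor is a finite, surjective, purely inseparable morphism
$$C\times_{F'}C\to C\times_{F'}C^{(p)}.$$
Suppose that these two $F$-varieties are stably birational. Then, over $F^a$,
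the surface $C\times C^{(p)}$ is stably birational to $D\times D$ for a
conjugate $D$ of $C$. These surfaces contain no rational curves, so they are
isomorphic. A morphism from a product of two curves to $D$ factors through one
of the projections, because non-constant maps from a curve to $D$ are rigid.
It follows that $C\cong D\cong C^{(p)}$, a contradiction.
\end{proof}

\section{The Serre invariant}

In this section and the next, $R$ is an excellent henselian discrete valuation
ring of characteristic $p>0$, with quotient field $K$, valuation $v_K$,
uniformizer $t$ and perfect residue field $k$. We denote by $K^u$ the maximal
unramified extension of the completion $\widehat{K}$, and by $R^u$ its
valuation ring. The extension $K^u/K$ is separable.

The Serre invariant does not vanish on $\LL$, so Theorem \ref{thm-LL} does not
apply to it. In characteristic zero, Nicaise studies how it stabilizes along
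exhaustions by bounded sets \cite{nicaise}. We use such a stabilization as the
definition.

\subsection{Admissible sets}
For a smooth, separated, quasi-compact rigid $\widehat{K}$-variety $V$, Loeser
and Sebag \cite[\S\,4.5]{LS} show that the class
$$S(V)\in K_0(\Var_k)/(\LL-1)$$
of the special fiber of a formal weak N\'eron model does not depend on the
model. It follows that $S$ is multiplicative. A closed disc has invariant $1$,
and a circle $v_K(x)=c$ with $c\in\Z$ has invariant $0$.

Let $U$ be a smooth $K$-variety. We call a subset of $U(K^u)$
\emph{admissible} if it has the form $V(K^u)$, for a quasi-compact open
subvariety $V$ of the rigid analytification of $U$. Finitely many such $V$ are
the generic fibers of open subsets of one formal model of their union. By
smoothening this model, we see that admissible sets are stable under finite
unions and differences, that $S(V)$ depends only on $V(K^u)$, and that $S$ is
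additive on admissible sets.

We use two standard facts.
\begin{itemize}
\item[(G)] Let $\mathcal{X}$ be an $R$-scheme of finite type, and let
$\mathcal{I}$ be a coherent ideal whose zero scheme has no $R^u$-point. Then
the order $\ord_x\mathcal{I}$ is bounded for $x\in\mathcal{X}(R^u)$. This is
Greenberg's theorem \cite{greenberg}.
\item[(T)] Let $(x_1,\ldots,x_n):V\to\A^n$ be \'etale, with $V$ separated and
quasi-compact. For large $c$, the translation action of the polydisc of radius
$|t|^c$ lifts to $V$. In particular, the locus $v_K(x_1),\ldots,v_K(x_e)\geq c$
is the product of the locus $x_1=\cdots=x_e=0$ with a polydisc, compatibly
with the coordinates. This is the implicit function theorem, in the form used
for tubular neighbourhoods in \cite{kiehl}.
\end{itemize}

\subsection{Truncations}
A \emph{truncation} of a smooth $K$-variety $U$ consists of a proper
$R$-scheme $\mathcal{X}$, an open immersion $U\to\mathcal{X}_K$, and coherent
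ideals $\mathcal{I}_1,\ldots,\mathcal{I}_r$ whose zero loci on $\mathcal{X}_K$
have union $\mathcal{X}_K\setminus U$. For $\lambda\in\Z^r$, the set
$$U_\lambda=\{x\in\mathcal{X}(R^u)\mid
\ord_x\mathcal{I}_j\leq\lambda_j\text{ for all }j\}$$
is admissible in $U(K^u)$. Every admissible set is contained in some
$U_\lambda$.

\begin{lemma}\label{lemm-stable}
Assume that $K$ satisfies \textup{(R$^+$)}. Then $S(U_\lambda)$ is constant
once all $\lambda_j$ are large. This value, which we denote by $S(U)$, does
not depend on the truncation.
\end{lemma}
\begin{proof}
We may assume that $U$ is integral. Let $X$ be an snc-model of $U$ over its
closure in $\mathcal{X}_K$, on which the $\mathcal{I}_j$ become invertible. A
regular variety is smooth at every point with separable residue field. So the
open set $X^\circ$ where $X$ and all strata of $X\setminus U$ are smooth
contains all $K^u$-points of $X$. By (G), the set $X(K^u)$ is admissible in
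$X^\circ$.

We partition $X(K^u)$ into finitely many admissible sets $V$, each contained
in a chart with \'etale coordinates $x_1,\ldots,x_n$ in which $X\setminus U$
is given by $x_1\cdots x_e=0$. After refining the partition, we have on each
$V$
$$\ord_x\mathcal{I}_j=b_j+\sum_{i\leq e}N_{ij}\,v_K(x_i)$$
with constant integers $b_j$ and $N_{ij}\geq 0$. Fix $c$ as in (T). If all
$\lambda_j$ are large, then $U_\lambda\cap V$ contains the set $V_0$ defined
by $v_K(x_i)<c$ for all $i\leq e$. The rest of $U_\lambda\cap V$ is a finite
disjoint union of sets of the form
$$\{x\in V\mid v_K(x_i)=c_i\text{ for all }i\leq e\},$$
with $c_i\geq c$ for some $i$. By (T), each of these is a product with a
circle. Hence $S(U_\lambda\cap V)=S(V_0)$.

Given two truncations, we form a third one from the closure of $U$ in the
product of the two models, with both families of ideals. If the parameters of
one family are large compared to those of the other, we recover the sets
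$U_\lambda$ of the other truncation. So the three stable values agree.
\end{proof}

We call a $K$-variety \emph{negligible} if it has no point with values in a
separable extension of $K$.

\begin{lemma}\label{lemm-add}
Assume that $K$ satisfies \textup{(R$^+$)}. Let $Y$ be a closed subvariety of
a smooth $K$-variety $U$. If $Y$ is negligible, then $S(U)=S(U\setminus Y)$.
If $Y$ is smooth, then $S(U)=S(U\setminus Y)+S(Y)$.
\end{lemma}
\begin{proof}
A truncation of $U$ restricts to one of $Y$. It gives a truncation of
$U\setminus Y$ if we add the ideal $\mathcal{J}$ of the closure of $Y$. Fix a
large $\lambda$. For large $\mu$, the difference $S(U)-S(U\setminus Y)$ is the
invariant of the tube
$$T_\mu=\{x\in U_\lambda\mid\ord_x\mathcal{J}>\mu\}.$$
If $Y$ is negligible, then $T_\mu$ is empty for large $\mu$, by (G) applied to
a model of $U_\lambda$.

Let $Y$ be smooth, locally of codimension $e$. We cut $U_\lambda$ into
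admissible pieces on which we have \'etale coordinates and a set of generators
of $\mathcal{J}$. We subdivide according to which $e\times e$ minor of the
Jacobian matrix of the generators has the smallest valuation. Near $Y$, the
$e$ generators that belong to this minor are part of a system of \'etale
coordinates, and by Cramer's rule $\ord_x\mathcal{J}$ is the minimum of their
valuations. By (T), for large $\mu$, the set $T_\mu$ is piecewise the product
of $Y_\lambda$ with a polydisc. Thus $S(T_\mu)=S(Y)$.
\end{proof}

\begin{theorem}\label{thm-serre}
Assume that $K$ satisfies \textup{(R$^+$)}. Then $S$ extends to a ring
morphism
$$S:K_0(\Var_K)\to K_0(\Var_k)/(\LL-1)$$
with $S(\LL)=1$. It agrees with the motivic Serre invariant on the varieties
of type \textup{(N)} of \cite[3.5]{EN}, in particular on smooth proper
varieties. If $X(K)$ is empty, then $S(X)$ is the class of a $k$-variety
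without $k$-rational points.
\end{theorem}
\begin{proof}
An integral variety has a regular dense open subset that is either smooth or
negligible. So every variety has a stratification into smooth and negligible
strata. We give the negligible strata the value $0$ and take the sum. Two
stratifications have a common refinement. By Lemma \ref{lemm-add}, applied to
one closed stratum at a time, refining does not change the sum. Hence $S$ is
well defined and additive.

A product of truncations is a truncation, and a product with a negligible
variety is negligible, so $S$ is multiplicative. The standard truncation of
$\A^1_K$ consists of discs, so $S(\LL)=1$. Let $X$ be of type (N), with smooth
locus $U$. Then $X\setminus U$ contributes nothing, and $U_\lambda=U(K^u)$ for
large $\lambda$. So $S(X)$ is computed by a weak N\'eron model of $U$.

Finally, let $U$ be a smooth stratum of any variety $X$. A $k$-point on a weak
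N\'eron model of $U_\lambda$ lifts to $U(\widehat{K})$. Since $K$ is
henselian, $U(K)$ is then non-empty.
\end{proof}

\section{Serre's question}

Serre asks whether a finite $\ell$-group acting on an affine space, over a
field of characteristic different from $\ell$, must fix a rational point
\cite{serre}. We can now follow the argument of \cite[5.17]{EN} in
characteristic $p$. We write $s(X)=\chi_c(S(X))$ for the rational volume. If
$k$ has $q$ elements, we write $\sharp S(X)\in\Z/(q-1)$ for the number of
$k$-points of $S(X)$. An action is \emph{good} if each orbit lies in an affine
open subset.

\begin{theorem}\label{thm-fixed}
Assume that $K$ satisfies \textup{(R$^+$)}. Let $\ell\neq p$ be a prime, and
let $X$ be a $K$-variety with a good action of a finite $\ell$-group $G$. Then
$$s(X)\equiv s(X^G)\mod\ell.$$
If $k$ has $q$ elements and $\ell$ divides $q-1$, then also
$\sharp S(X)\equiv\sharp S(X^G)\mod\ell$.
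\end{theorem}
\begin{proof}
By induction along a composition series, we may assume that $G$ has order
$\ell$. We stratify $X\setminus X^G$ into $G$-stable affine varieties that are
smooth or negligible. It is then enough to show that both invariants vanish
modulo $\ell$ on a smooth affine variety $U$ with free $G$-action.

Choose generators $f_1,\ldots,f_r$ of $\OO(U)$ that are permuted by $G$. They
define a truncation of $U$ in $(\Pro^1_R)^r$. If all $\lambda_j$ are equal to
a large integer $c$, then $U_\lambda$ is the set of $R^u$-points of
$$\mathcal{Y}=\Spec R[t^cf_1,\ldots,t^cf_r].$$
N\'eron's smoothening process \cite[\S\S\,3.4, 3.6]{BLR} is equivariant, as
explained in the proof of \cite[4.5]{EN}. Applied to $\mathcal{Y}$, it gives a
smooth quasi-projective $R$-scheme $\mathcal{U}$ with $G$-action, with generic
fiber $U$, such that $\mathcal{U}(R^u)=U_\lambda$. Thus
$S(U)=[\mathcal{U}_k]$.

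The fixed locus $\mathcal{U}^G$ is smooth over $R$ \cite[3.4]{edixhoven} and
has empty generic fiber, so it is empty. Hence $G$ acts freely on
$\mathcal{U}_k$. Therefore $\ell$ divides $\chi_c(\mathcal{U}_k)$
\cite[\S\,7.2]{serre}, and it divides $|\mathcal{U}(k)|$ if $k$ is finite.
\end{proof}

\begin{cor}\label{cor-fixed}
Assume that $K$ satisfies \textup{(R$^+$)}, and let $\ell\neq p$ be a prime.
Assume that $k$ is algebraically closed, or that $k$ has $q$ elements and
$\ell$ divides $q-1$. Then every finite $\ell$-group acting on $\A^n_K$ fixes
a $K$-rational point.
\end{cor}
\begin{proof}
We have $S(\A^n_K)=1$. If there were no rational fixed point, the last
assertion of Theorem \ref{thm-serre} would contradict Theorem \ref{thm-fixed}.
\end{proof}

\begin{remark}\label{rem-three2}
These proofs use (R$^+$) only up to the dimension of $X$. So Theorem
\ref{thm-fixed} and Corollary \ref{cor-fixed} are unconditional in dimension
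at most three.
\end{remark}

\begin{question}
Does Theorem \ref{thm-LL} remain true if we only assume that every integral
variety has a regular proper modification, with no condition of normal
crossings?
\end{question}

\begin{question}
Does (R$^+$) imply Bittner's presentation of $K_0(\Var_F)$ by blow-up
relations \cite{bittner}?
\end{question}

The method of Section \ref{sec-bir} compares two models without connecting
them by blow-ups with regular centers. A positive answer to the last question
therefore seems to require a different idea.

\end{document}
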